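\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\F}{\mathbb F_q}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title[The least prime polynomial in a progression]
{On the least prime polynomial in a progression and long gaps in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $q$ be a fixed power of an odd prime $p$. For non-zero $f\in\F[t]$ we put $|f|=q^{\deg f}$. A \emph{prime} of $\F[t]$ is a monic irreducible polynomial, and $\rad f$ is the product of the primes dividing $f$. For a monic non-constant $K$, let $P(K)$ be the least $X$ such that every reduced residue class modulo $K$ contains an irreducible $f$ with $|f|\leq X$. We do not require $f$ to be monic, so our lower bounds for $P(K)$ remain true if we do.

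The corresponding quantity $P(k)$ for a positive integer $k$ was studied by Pomerance \cite{po}. He showed that $P(k)\geq(e^\gamma+o(1))\varphi(k)\log k$. It follows that the first $\varphi(k)$ primes not dividing $k$ fill all reduced classes for only finitely many $k$. Hajdu, Saradha and Tijdeman \cite{hst} determined these $k$ under the Riemann Hypothesis, and Yang and Togb\'e \cite{yt} did so unconditionally. Behind these results lies the question of how far $P(k)$ exceeds $\varphi(k)\log k$. The following answer was predicted in \cite{gp}.

\vskip 2mm

\noindent
{\bf Conjecture of Granville and Pomerance.} $P(k)\gg\varphi(k)\log^2k$.

\vskip 2mm

\noindent
For the related problem of long gaps, Erd\H{o}s \cite{e2} asked for gaps of length $(\log x)^{1+c}$ between primes up to $x$, with some $c>0$. Improving on \cite{fgkmt} and \cite{lps}, the recent preprints of OpenAI \cite{oa} and Shatunov \cite{sh} show that

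\vskip 1mm

\begin{itemize}
\item
{\it there are gaps of length $\log x\,(\log\log x)^{2-o(1)}$ up to $x$;}
\item
{\it $P(k)\gg\varphi(k)\log k\log\log k$ for all large $k$;}
\item
{\it $P(k)\geq\varphi(k)\log k\,(\log\log k)^{2-o(1)}$ for almost all $k$.}
\end{itemize}

\vskip 1mm

\noindent
A gain of a power of the logarithm is not known for gaps, nor for any infinite sequence of moduli. In $\F[t]$ the logarithm becomes the degree $n$. Counting primes gives the bound $n$ in both problems, and the above results correspond to gains of powers of $\log n$. In this paper we gain a power of $n$, for every odd $q$. All constants may depend on $q$.

\begin{theorem}\label{least}
There is a constant $c>0$ such that every monic $K\in\F[t]$ of degree $n\geq2$ satisfies
$$
P(K)\geq c\,\frac{|K|}{|\rad K|^{6p}}\left(\frac n{\log n}\right)^{p/(p-1)}.
$$
In particular, $P(K)\geq|K|\,n^{p/(p-1)-o(1)}$ as $K$ runs through the powers of any fixed monic non-constant polynomial.
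\end{theorem}

\begin{theorem}\label{gaps}
For every large $n$ there are a monic $F\in\F[t]$ of degree $n$ and an integer $h$ with
\begin{equation}\label{size}
q^h\gg\left(\frac n{\log n}\right)^{p/(p-1)}
\end{equation}
such that all the $q^h$ polynomials $F+g$ with $\deg g<h$ are reducible.
\end{theorem}

Theorem \ref{gaps} answers the polynomial form of the question of Erd\H{o}s in every odd characteristic. Over $\mathbb F_3$, for instance, it gives gaps of length $n^{3/2-o(1)}$. The method also applies to the M\"obius function $\mu$ of $\F[t]$.

\begin{theorem}\label{mobius}
Let $\sigma\in\{1,-1\}$. For every large $n$ there are coprime $a,K\in\F[t]$, $K\neq0$, and an integer $h$ satisfying \eqref{size} such that
$$
\deg(a+gK)\leq n\quad\text{and}\quad\mu(a+gK)=\sigma\qquad\text{whenever }\deg g<h.
$$
\end{theorem}

If the non-zero values of $\mu$ at monic polynomials were independent random signs, such a progression would almost surely have only $O(n)$ terms. So this model fails by a power of $n$.

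We start, as Erd\H{o}s \cite{e1} and Rankin \cite{ra} did, from a progression of small polynomials $N$, and move it so that reducible terms keep a small prime factor. The difficulty always lies with the irreducible $N$. We treat them without sieving, by arranging that the move reverses the sign of $\mu$. This needs congruences only at the primes dividing the derivatives $N'$, and $q^h$ terms have at most $q^{h(p-1)/p}$ different derivatives.

The link between $\mu$ and the derivative is Pellet's formula \cite{pe}, see also Swan \cite{sw}. The resulting periodicity of $\mu$ on polynomials with a fixed derivative is due to Conrad, Conrad and Gross \cite{ccg}, who used it to exhibit obstructions to primality. Sawin and Shusterman \cite{ss} split progressions according to the derivative in order to prove cancellation. Parity obstructions in intervals of $q$ or $q^2$ polynomials appear in \cite{bbr}, \cite{kr} and \cite{kur}. For fixed odd $q$, we know of no earlier construction of gaps of length $n^{1+c}$.

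\section{Lemmas}

Let $\chi$ be the quadratic character of $\F$, with $\chi(0)=0$. The letter $\pi$ always denotes a prime of $\F[t]$, and $\leg F\pi$ is the quadratic residue symbol, equal to $0$ if $\pi\mid F$. For $G=b\prod\pi^{e_\pi}$ with $b\in\F^*$, we put
$$
\leg FG=\prod_{\pi\mid G}\leg F\pi^{e_\pi}.
$$
This symbol is multiplicative in $F$ and in $G$. It depends on $F$ only through its residues modulo the primes dividing $G$. We put $\mu(bf)=\mu(f)$ for $b\in\F^*$, so that $\mu(f)=-1$ for every irreducible $f$. Roots are taken in $\overline{\mathbb F}_q$ with multiplicity, and $\deg0=-\infty$.

\begin{lemma}\label{known}
The following statements hold.

\noindent
{\rm (i)} If $f$ has degree $d\geq1$ and roots $\alpha_1,\dots,\alpha_d$, then
$$
\mu(f)=(-1)^d\,\chi\Big(\prod_{i<j}(\alpha_i-\alpha_j)^2\Big).
$$

\noindent
{\rm (ii)} If $G\neq0$ has roots $\xi_1,\dots,\xi_e$, then $\leg FG=\chi\big(\prod_jF(\xi_j)\big)$.

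\noindent
{\rm (iii)} $\sum_{\deg\pi\leq y}\deg\pi\leq\frac32q^y$ for every real $y>0$.
\end{lemma}

\begin{proof}
These facts are classical, and we recall the reasons.

\noindent
(i) This is Pellet's formula, see \cite{pe} and \cite{sw}. Both sides vanish unless $f$ is squarefree. If it is squarefree, the Frobenius map permutes the roots with sign $(-1)^d\mu(f)$, and so multiplies $\prod_{i<j}(\alpha_i-\alpha_j)$ by this sign.

\noindent
(ii) We may assume that $G$ is a prime of degree $e$. Then both sides equal $F(\xi_1)^{(q^e-1)/2}$.

\noindent
(iii) The primes of degree $d$ divide $t^{q^d}-t$, so their degrees add up to at most $q^d$. We sum over $d\leq y$ and use $q\geq3$.
\end{proof}

Let $f'\neq0$. Suppose that $f$ has degree $d$ and leading coefficient $u$, and that $f'$ has degree $e$ and leading coefficient $v$. Define
$$
\varepsilon(f)=(-1)^d\,\chi\big((-1)^{d(d-1)/2+de}\,u^{d+e}\,v^d\big).
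$$
This sign depends only on $u$, $v$ and the residues of $d$ and $e$ modulo $4$.

\begin{lemma}\label{pellet}
If $f'\neq0$, then $\mu(f)=\varepsilon(f)\leg f{f'}$.
\end{lemma}

\begin{proof}
Let $\alpha_1,\dots,\alpha_d$ be the roots of $f$ and $\xi_1,\dots,\xi_e$ those of $f'$. The factorization of $f$ gives
$$
\prod_if'(\alpha_i)=u^d(-1)^{d(d-1)/2}\prod_{i<j}(\alpha_i-\alpha_j)^2,
$$
and the factorization of $f'$ gives
$$
\prod_if'(\alpha_i)=v^d\prod_{i,j}(\alpha_i-\xi_j)=v^d(-1)^{de}u^{-e}\prod_jf(\xi_j).
$$
We apply $\chi$ to both expressions and use Lemma \ref{known} (i) and (ii).
\end{proof}

\begin{lemma}\label{transfer}
Let $B$ be the $4p$-th power of a monic polynomial. Let $A$ be coprime to $B$, with $A'=0$ and $\deg A<\deg B$. Then for every $N$ with $N'\neq0$ we have
$$
\mu(A+BN)=\varepsilon(N)\leg{A+BN}{N'}.
$$
\end{lemma}

\begin{proof}
Put $f=A+BN$. Since $A'=B'=0$, we have $f'=BN'$. Thus $f$ and $f'$ have the same leading coefficients as $N$ and $N'$, respectively. Their degrees are larger by $\deg B$, which is a multiple of $4$. Hence $\varepsilon(f)=\varepsilon(N)$. Further $\leg fB=1$, because $B$ is a square coprime to $f$. The assertion now follows from Lemma \ref{pellet}.
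\end{proof}

\begin{lemma}\label{few}
Let $h\geq1$. The polynomials $g$ with $\deg g<h$ have at most $q^{h(p-1)/p}$ different derivatives.
\end{lemma}

\begin{proof}
These polynomials form a space of dimension $h$ over $\F$. Differentiation is linear, and it annihilates the $\lceil h/p\rceil$ monomials $t^{ip}$ with $0\leq ip<h$.
\end{proof}

\section{A criterion for a polynomial to be reducible}

Compare Lemmas \ref{pellet} and \ref{transfer}. A prime factor of $N'$ which divides $A$ makes the same contribution to $\mu(A+BN)$ as to $\mu(N)$. We let this happen at all prime factors of $N'$ but one, and use the remaining one to reverse the sign.

\begin{lemma}\label{criterion}
Let $A$ and $B$ be as in Lemma \ref{transfer}, and let $\pi_0$ be a prime factor of $B$ with $\leg A{\pi_0}=-1$. Suppose that $N$ satisfies the following conditions.

\noindent
{\rm (i)} $N\equiv1\pmod{\pi_0}$.

\noindent
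{\rm (ii)} $N'=\pi_0D$, where $D\neq0$ and every prime factor of $D$ divides $A$.

\noindent
{\rm (iii)} Every prime factor of $N$ of degree at most $\frac12\deg N$ divides $A$.

\noindent
Then $A+BN$ is reducible.
\end{lemma}

\begin{proof}
Put $f=A+BN$. By (ii), $N$ is not constant, and $\deg f>\deg N$. If $N$ is reducible, it has a prime factor of degree at most $\frac12\deg N$. By (iii) this prime divides $f$, and so $f$ is reducible.

Now let $N$ be irreducible. Every prime factor $\pi$ of $D$ divides $A$. Hence $f\equiv BN\pmod\pi$ and $\pi\nmid B$. As $B$ is a square, we get $\leg fD=\leg ND$. At the prime $\pi_0$ we have
$$
\leg f{\pi_0}=\leg A{\pi_0}=-1\qquad\text{and}\qquad\leg N{\pi_0}=1.
$$
Therefore Lemmas \ref{transfer} and \ref{pellet} give
$$
\mu(f)=\varepsilon(N)\leg f{N'}=-\varepsilon(N)\leg N{N'}=-\mu(N)=1.
$$
Thus $f$ is reducible in this case too.
\end{proof}

\section{An explicit result}

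We now choose a progression to all of whose terms the criterion applies, with the same $A$ and the same $\pi_0$.

\begin{theorem}\label{explicit}
Let $R$ be monic and squarefree of degree $r\geq1$, let $h\geq1$, and put $H=h+pr$. Let $B$ be the $4p$-th power of a monic polynomial. Suppose that $R\mid B$, that every prime factor of $B$ of degree less than $H$ divides $R$, and that
\begin{equation}\label{budget}
\deg B\geq p\left(Hq^{h(p-1)/p}+\tfrac32q^{H/2}+r\right).
\end{equation}
Then $P(K)\geq q^h|R^pB|$ for every monic multiple $K$ of $R^pB$.
\end{theorem}

\begin{proof}
Fix a prime $\pi_0\mid R$ and write $R=\pi_0R_1$. For $\deg g<h$ put
$$
N_g=1+\pi_0R+gR^p.
$$
Then $N_g\equiv1\pmod R$. Also $\deg N_g<H$, because $\deg(\pi_0R)\leq2r<pr$. Differentiating, we obtain $N_g'=\pi_0D_g$, where
$$
D_g=2\pi_0'R_1+\pi_0R_1'+g'R^{p-1}R_1.
$$
Modulo $\pi_0$ we have $D_g\equiv2\pi_0'R_1$, and modulo $R_1$ we have $D_g\equiv\pi_0R_1'$. Recall that $p$ is odd and that a squarefree polynomial over $\F$ is coprime to its derivative. It follows that $D_g$ is coprime to $R$, and in particular $D_g\neq0$. Note that $\deg D_g<H$ and that $D_g$ depends only on $g'$.

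Let $M$ be the product of all primes $\pi\nmid R$ which divide some $D_g$ or have degree at most $H/2$. By Lemma \ref{few} and Lemma \ref{known} (iii),
\begin{equation}\label{degM}
\deg M\leq Hq^{h(p-1)/p}+\tfrac32q^{H/2}.
\end{equation}
By the Chinese Remainder Theorem there is a polynomial $w$ coprime to $R$ with $\deg w<r$ and $\leg{Mw}{\pi_0}=-1$. Put
$$
A=(Mw)^p.
$$
Then $A'=0$ and $\leg A{\pi_0}=(-1)^p=-1$. By \eqref{budget} and \eqref{degM}, $\deg A<\deg B$. The prime factors of $A$ have degree less than $H$ and do not divide $R$. Hence $A$ is coprime to $B$.

Each $N_g$ satisfies conditions (i) and (ii) of Lemma \ref{criterion} by construction. A prime factor of $N_g$ of degree at most $\frac12\deg N_g$ does not divide $R$, so it divides $M$. This gives condition (iii). Thus, with
$$
a=A+B(1+\pi_0R)\qquad\text{and}\qquad K_1=R^pB,
$$
the polynomial $a+gK_1=A+BN_g$ is reducible whenever $\deg g<h$.

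Since $a\equiv A\pmod B$ and $R\mid B$, the class of $a$ modulo $K_1$ is reduced. Since $\deg a<\deg K_1$, every $f$ in this class with $|f|<q^h|K_1|$ has the form $a+gK_1$ with $\deg g<h$. Hence every irreducible $f$ in the class satisfies $|f|\geq q^h|K_1|$. Finally, if $K_1\mid K$, this class contains a reduced class modulo $K$.
\end{proof}

\section{Proofs of the theorems}

Throughout this section we write $Y=(n/\log n)^{p/(p-1)}$. For $n\geq3$ we have $Y\leq n^{3/2}$.

\begin{proof}[Proof of Theorem \ref{least}]
Let $c$ with $0<c<1/q$ be sufficiently small in terms of $q$, and put $s=\deg\rad K$. The class of $1$ shows that $P(K)\geq|K|$. So we may assume that
\begin{equation}\label{assume}
cY>q^{6ps}.
\end{equation}
Then $n$ is large, because $c$ is small. Also $6ps\leq\frac32\log n$.

Write $K=\prod\pi^{e_\pi}$ and put
$$
R=\prod_{e_\pi\geq5p}\pi,\qquad B=\prod_{\pi\mid R}\pi^{4p\lfloor(e_\pi-p)/(4p)\rfloor},\qquad r=\deg R.
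$$
Then $B$ is a $4p$-th power with $\rad B=R$. Further $R^pB$ divides $K$, and the quotient divides $(\rad K)^{5p}$. Hence
\begin{equation}\label{large}
|R^pB|\geq q^{-5ps}|K|\qquad\text{and}\qquad\deg B\geq n-6ps\geq\frac n2.
\end{equation}
In particular $r\geq1$.

Let $H$ be the integer with $cY<q^H\leq qcY$, and put $h=H-pr$. By \eqref{assume} we have $h\geq1$. Also $H\leq\frac32\log n$, and
$$
q^{h(p-1)/p}\leq(qc)^{(p-1)/p}\frac n{\log n}\leq(qc)^{2/3}\frac n{\log n}.
$$
So the right-hand side of \eqref{budget} is at most
$$
p\left(\tfrac32(qc)^{2/3}n+\tfrac32n^{3/4}+\log n\right)\leq\frac n2,
$$
since $c$ is small and $n$ is large. By Theorem \ref{explicit} and \eqref{large},
$$
P(K)\geq q^{H-pr}q^{-5ps}|K|\geq cYq^{-6ps}|K|,
$$
as required.
\end{proof}

\noindent{\bf Remark.} Theorem \ref{explicit} also covers some moduli with a large radical. For example, let $K=t^{5p}\pi^{4p}$ with $\pi$ any prime of large degree. Taking $R=t$, $B=(t\pi)^{4p}$ and $H$ as above, we get $P(K)\gg|K|Y$. On the other hand, our exponent $p/(p-1)$ falls short of the conjectured value $2$. The method gives nothing for squarefree moduli and, as it rests on differentiation, nothing for the rational integers.

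\begin{proof}[Proof of Theorem \ref{gaps}]
Let $c$ be the constant of Theorem \ref{least}. Let $h$ be the largest integer with $q^h\leq\frac13cq^{-6p}Y$, and put $m=n+1-h$. Then \eqref{size} holds, and for large $n$ we have $h\geq1$ and $n/2\leq m\leq n$. Theorem \ref{least} gives
$$
P(t^m)\geq cq^{m-6p}\,2^{-3/2}\,Y\geq q^{m+h}>q^n.
$$
So there is a polynomial $a$ with $\deg a<m$ and $a(0)\neq0$ whose class modulo $t^m$ contains no irreducible polynomial of degree at most $n$. Multiplying by a constant, we may assume that $a(0)=1$.

Put $F=t^na(1/t)$, which is monic of degree $n$. Suppose that $f=F+g$ is irreducible for some $g$ with $\deg g<h$. Then $f(0)\neq0$, so $t^nf(1/t)$ is irreducible of degree $n$. But
$$
t^nf(1/t)=a+t^ng(1/t)\equiv a\pmod{t^m},
$$
which contradicts the choice of $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mobius}]
Let $h$ be the largest even integer not divisible by $p$ for which
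$$
5ph\,q^{h(p-1)/p}\leq n.
$$
For large $n$ we have $2\leq h\ll\log n$. One of $h+2$ and $h+4$ is not divisible by $p$, so \eqref{size} follows from the maximality of $h$.

For $\deg g<h$ put $N_g=t^h+g$. Then $N_g'$ has degree $h-1$ and leading coefficient $h$. Hence $\varepsilon(N_g)=\varepsilon(t^h)$ for all $g$. Let $M$ be the product of the primes dividing some $N_g'$. By Lemma \ref{few}, $1\leq\deg M\leq hq^{h(p-1)/p}$. Choose $b\in\F^*$ with $\chi(b)=\sigma\varepsilon(t^h)$, and put
$$
K=M^{4p},\qquad a=b+t^hK.
$$
Then $a$ and $K$ are coprime, and $a+gK=b+KN_g$ has degree $h+4p\deg M\leq n$. This polynomial is congruent to $b$ modulo every prime factor of $N_g'$. By Lemma \ref{transfer} with $A=b$, $B=K$ and by Lemma \ref{known} (ii),
$$
\mu(a+gK)=\varepsilon(t^h)\leg b{N_g'}=\varepsilon(t^h)\chi(b)^{h-1}=\sigma,
$$
because $h-1$ is odd.
\end{proof}

\end{document}
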